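# Counterexamples to Stanley's conjecture for monomial ideals and to Garsia's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanley's inequality $\operatorname{sdepth}M\ge\operatorname{depth}M$ is known to fail, by one, for some quotients $S/I$. We show that it also fails for monomial ideals, and that for both $I$ and $S/I$ the ratio $\operatorname{sdepth}/\operatorname{depth}$ can be arbitrarily small. The basic example comes from a Cohen–Macaulay poset whose order complex is not partitionable, which disproves Garsia's conjecture. We also disprove conjectures of Katthän and Herzog and answer a question of Seyed Fakhari. No computer calculation is used.

## 1. Introduction

Let $S=K[x_1,\dots,x_n]$, where $K$ is any field. A *Stanley decomposition* of a finitely generated $\mathbb Z^n$-graded module $M$ is a finite decomposition $M=\bigoplus u_iK[Z_i]$ of graded vector spaces, where $Z_i$ is a set of variables and $u_iK[Z_i]$ is free over $K[Z_i]$. The *Stanley depth* $\operatorname{sdepth}M$ is the maximum of $\min_i|Z_i|$ over all such decompositions. Stanley [St] conjectured in 1982 that $\operatorname{sdepth}M\ge\operatorname{depth}M$.

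### Previous results

Duval, Goeckner, Klivans and Martin [DGKM] constructed a non-partitionable Cohen–Macaulay complex, and hence a quotient with $\operatorname{sdepth}S/I=\operatorname{depth}S/I-1$. Juhnke-Kubitzke and Venturello [JV] gave a balanced example. Doolittle and Goeckner [DG] found $k$-fold acyclic complexes with no partition into intervals of rank $k$.

To my knowledge, the following problems have remained open.

1. **Stanley's conjecture for ideals:** $\operatorname{sdepth}I\ge\operatorname{depth}I$ for every monomial ideal $I$; see [Ka, KY]. It is known when $\operatorname{pd}I\le1$; see [Ka, proof of Theorem 3.1].
2. **Garsia's conjecture** ([Ga, Remark 5.2], as stated in [DGKM]): order complexes of Cohen–Macaulay posets are partitionable.
3. **Katthän's conjecture** [Ka, DGKM]: $\operatorname{sdepth}S/I\ge\operatorname{depth}S/I-1$.
4. **Herzog's conjecture** [He, Conjecture 64]: $\operatorname{sdepth}I\ge\operatorname{sdepth}S/I$. Keller and Young [KY] proved the strict inequality for squarefree ideals in at most seven variables.
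5. **Seyed Fakhari's question** [SF, Question 2.1]: do $I^k$ and $S/I^k$ satisfy Stanley's inequality for $k\gg0$?

### New results

All five have negative answers, over every field.

**Theorem A.** *There is a poset with $132$ elements whose order complex is three-dimensional, Cohen–Macaulay and not partitionable. The cover ideal $J\subset K[x_1,\dots,x_{132}]$ of its incomparability graph has a linear resolution and satisfies*
$$\operatorname{sdepth}J\le129<130\le\operatorname{depth}J.$$

**Theorem B.** *Let $\varepsilon>0$. There are squarefree monomial ideals $I$ of arbitrarily large depth with*
$$\operatorname{sdepth}I<\varepsilon\operatorname{depth}I.$$
*There are also Cohen–Macaulay Stanley–Reisner rings $S/I$ of arbitrarily large depth with $\operatorname{sdepth}S/I<\varepsilon\operatorname{depth}S/I$.*

**Theorem C.** *For every $q$ there is a monomial ideal in $6q$ variables with $\operatorname{sdepth}I\le6$ and $\operatorname{sdepth}S/I\ge q$. For every $\varepsilon>0$ there is a squarefree monomial ideal with $\operatorname{sdepth}I<\varepsilon\operatorname{sdepth}S/I$.*

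**Corollary D.** *There is a monomial ideal $I$ such that $I^k$ violates Stanley's inequality for every $k\ge1$. The same statement holds with $S/I^k$ in place of $I^k$.*

By [Ka, Theorem 3.1], Theorem B also refutes Katthän's conjecture that the Betti poset determines the Stanley projective dimension.

### Method and credits

Campos, Gunderson, Morey, Paulsen and Polstra [CGMPP] prove Stanley's inequality for quotients by path ideals of paths. They pass both invariants through one chain of exact sequences
$$0\to S/(C_{i-1}:z_i)\to S/C_{i-1}\to S/C_i\to0,\qquad C_i=(C_{i-1},z_i).\tag{1}$$
This works because Stanley depth satisfies the part of the Depth Lemma that bounds the *middle* term [Ra].

Similar chains appear in the standard shelling argument that controls our building blocks. We then assemble the blocks by exact sequences in which the new ideal is the *right-hand* term. The Depth Lemma still bounds the depth, while counting arguments show that the Stanley depth drops.

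Gluing many copies of a complex and applying the pigeonhole principle is an idea of [DGKM]; we glue in two directions at once. The substitution in Section 4 is a variant of the expansion functor of Bayati and Herzog [BaH]. Amplifying a gap by block composition, and relaxing partitions to nonnegative combinations of subcubes, are ideas from query complexity; see [GJ].

## 2. Preliminaries

Let $V$ be a set of $n$ elements indexing the variables, and write $x^F=\prod_{v\in F}x_v$. An *interval* is a family $[R,F]=\{G:R\subseteq G\subseteq F\}$ with $R\subseteq F$. Its *top* is $F$ and its *rank* is $|F\setminus R|$. A pure complex is *partitionable* if it has a partition into intervals whose tops are facets.

For a squarefree monomial ideal $I$, put $\mathcal U(I)=\{F:x^F\in I\}$. For a simplicial complex $\Delta\subseteq2^V$, let $I_\Delta$ be its Stanley–Reisner ideal, and put
$$J(\Delta)=(x^{V\setminus F}:F\in\Delta).$$
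Thus $\mathcal U(J(\Delta))$ consists of the complements of the faces of $\Delta$.

We use the following standard results.

* **Herzog–Vladoiu–Zheng** [HVZ]. For squarefree $I$, $\operatorname{sdepth}I$ is the maximum, over interval partitions of $\mathcal U(I)$, of the least size of a top. The same holds for $S/I$ with the family $2^V\setminus\mathcal U(I)$.
* **Eagon–Reiner** [MS, Theorem 5.56]. $\Delta$ is Cohen–Macaulay if and only if $J(\Delta)$ has a linear resolution.
* **Hochster** [MS, Corollaries 1.40 and 5.12]. The Betti numbers of squarefree monomial ideals lie in squarefree degrees $\sigma\subseteq V$, and
$$\beta_{i,\sigma}(J(\Delta))=\dim\tilde H_{i-1}(\operatorname{lk}_\Delta(V\setminus\sigma)),\qquad \beta_{i,\sigma}(I_\Delta)=\dim\tilde H_{|\sigma|-i-2}(\Delta|_\sigma).$$
* **Skeleta** [BrH, Exercise 5.1.23]. If $\operatorname{depth}S/I_\Delta\ge D$, then the faces of size at most $D$ form a Cohen–Macaulay complex of dimension $D-1$.

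Say that $\Delta$ has *type $(d,r)$* if $J(\Delta)$ has an $(n-d)$-linear resolution of length at most $r$.

**Lemma 2.1.**

(a) *Let $F_1,\dots,F_s$ be the facets of $\Delta$, all of size $d$. Suppose each $F_i$ has a subset $R_i$, with $|R_i|\le r$, such that $R_i$ lies in no earlier facet, while $F_i\setminus\{v\}$ lies in an earlier facet for every $v\in R_i$. Then $\Delta=\bigsqcup_i[R_i,F_i]$, and $\Delta$ has type $(d,r)$.*

(b) *If $\Delta_1,\Delta_2$ have type $(d,r)$ and $\Delta_1\cap\Delta_2$ has type $(d-1,r-1)$, then $\Delta_1\cup\Delta_2$ has type $(d,r)$.*

*Proof.* (a) The faces of $F_i$ lying in no earlier facet form the interval $[R_i,F_i]$. In (1), take $C_0=0$ and $z_i=x^{V\setminus F_i}$. Then
$$C_{i-1}:z_i=(x^{F_i\setminus F_j}:j<i)=(x_v:v\in R_i).$$
So $C_i/C_{i-1}$ is resolved by a Koszul complex of length at most $r$, starting in degree $n-d$. Apply the long exact Tor sequence and induct on $i$.

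(b) Apply the long exact Tor sequence to
$$0\to J(\Delta_1\cap\Delta_2)\to J(\Delta_1)\oplus J(\Delta_2)\to J(\Delta_1\cup\Delta_2)\to0.\qquad\square$$

## 3. The basic example

### A poset with twelve elements

Define $P$ by the cover relations
$$a_1<b_0,b_1,b_2;\qquad a_2<b_2,b_3;$$
$$b_0<c_0,c_1;\qquad b_1<c_0,c_2,c_3;\qquad b_2<c_1,c_2,c_3;\qquad b_3<c_1,c_2;$$
$$c_0,c_1,c_2<d_1;\qquad c_2,c_3<d_2.$$

Let $X$ be its order complex, and write $ijkl$ for the chain $a_ib_jc_kd_l$. The following tables list all $17$ facets, in an order satisfying Lemma 2.1(a).

| $F$ | 1221 | 2221 | 1222 | 2222 | 1121 | 1122 | 1211 | 2211 | 1232 |
|---|---|---|---|---|---|---|---|---|---|
| $R$ | $\emptyset$ | $a_2$ | $d_2$ | $a_2d_2$ | $b_1$ | $b_1d_2$ | $c_1$ | $a_2c_1$ | $c_3$ |

| $F$ | 2232 | 1132 | 2321 | 2322 | 2311 | 1101 | 1011 | 1001 |
|---|---|---|---|---|---|---|---|---|
| $R$ | $a_2c_3$ | $b_1c_3$ | $b_3$ | $b_3d_2$ | $b_3c_1$ | $c_0$ | $b_0$ | $b_0c_0$ |

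Hence $X$ has type $(4,2)$. Split $P$ into
$$P^-=\{a_1,a_2,b_1,b_2,c_3\},\qquad H=\{b_0,c_0\},\qquad P^+=\{b_3,c_1,c_2,d_1,d_2\}.$$
The part $P^-$ is closed downward and $P^+$ is closed upward. The order complexes $X^\pm$ of $P^\pm\cup H$ have the following facets:
$$X^-:\quad a_1b_0c_0,\quad a_1b_1c_0,\quad a_1b_1c_3,\quad a_1b_2c_3,\quad a_2b_2c_3;$$
$$X^+:\quad b_0c_0d_1,\quad b_0c_1d_1,\quad b_3c_1d_1,\quad b_3c_2d_1,\quad b_3c_2d_2.$$
In each list, every triangle after the first adds a new vertex along an old edge. So $X^-$ and $X^+$ have type $(3,1)$.

### Replicating the two parts

Let $P_N$ consist of $H$, $N$ copies of $P^-$, and $N$ copies of $P^+$. Declare $u<v$ if this holds for their images in $P$ and they do not lie in different copies of the same part.

This relation is transitive. Indeed, suppose $u<v<w$ and both $u,w$ lie over $P^-$. Then so does $v$, since $P^-$ is closed downward, and so all three lie in one copy. The argument for $P^+$ is symmetric, and the other cases are immediate.

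Let $\Gamma_N$ be the order complex of $P_N$. It has $n=10N+2$ vertices. It is the union of $N^2$ copies $X_{ij}$ of $X$, where $X_{ij}$ uses copy $i$ of $P^-$ and copy $j$ of $P^+$.

**Lemma 3.1.** *$\Gamma_N$ has type $(4,2)$.*

*Proof.* We apply Lemma 2.1(b) repeatedly.

* The $N$ copies of $X^+$ meet pairwise in the simplex on $H$, which has type $(2,0)$. Their union $Z$ therefore has type $(3,1)$.
* For fixed $i$, the $X_{ij}$ meet pairwise in the $i$th copy of $X^-$. So $Y_i=\bigcup_jX_{ij}$ has type $(4,2)$.
* The $Y_i$ meet pairwise in $Z$. So their union $\Gamma_N$ has type $(4,2)$. $\square$

Call a face *mixed* if its image meets both $P^-$ and $P^+$. A mixed face of $X$ has $N^2$ lifts to $\Gamma_N$, each lying in a unique $X_{ij}$. A subset of $H$ has one lift. Every other face has $N$ lifts.

By the partitions above, the polynomial $\sum_Fz^{|F|}$ equals $(1+z)^2(1+10z+17z^2)$ for $X$, and $(1+z)^2(1+5z)$ for $X^\pm$. The mixed faces of $X$ therefore contribute $17z^2(1+z)^2$, and
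$$\sum_{F\in\Gamma_N}z^{|F|}=(1+z)^2(1+10Nz+17N^2z^2).\tag{2}$$
Exactly $4+40N$ faces of $\Gamma_N$ are not mixed.

### The obstruction

Consider the following ten mixed triangles of $X$:
$$b_1c_0d_1,\quad b_1c_2d_1,\quad b_1c_2d_2,\quad b_1c_3d_2,\quad a_2c_3d_2,$$
$$a_2b_3d_2,\quad a_2b_3c_1,\quad a_2b_2c_1,\quad a_1b_2c_1,\quad a_1b_0c_1.$$
Each lies in exactly one facet. These facets are, respectively,
$$1101,\ 1121,\ 1122,\ 1132,\ 2232,\ 2322,\ 2311,\ 2211,\ 1211,\ 1011,$$
and they are distinct. The ten triangles have nine mixed edges,
$$b_1d_1,\ b_1c_2,\ b_1d_2,\ c_3d_2,\ a_2d_2,\ a_2b_3,\ a_2c_1,\ b_2c_1,\ a_1c_1,$$
and twelve other edges,
$$b_1c_0,\ b_1c_3,\ a_2c_3,\ a_2b_2,\ a_1b_2,\ a_1b_0,\ c_0d_1,\ c_2d_1,\ c_2d_2,\ b_3d_2,\ b_3c_1,\ b_0c_1.$$

Call the lifts of these triangles *special*. Then:

> $\Gamma_N$ has $10N^2$ special triangles. Together they have $9N^2+12N$ edges. No face contains two special triangles.

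**Proof of Theorem A.** Take $N=13$, so $n=132$. We claim that every interval partition of $\Gamma_N$ contains an interval $[R,F]$ with $|R|\ge3$.

Suppose not. The interval containing a special triangle then also contains one of its edges. Distinct special triangles lie in distinct intervals, because no face contains two of them. This gives an injection from the $1690$ special triangles to their $1677$ edges, a contradiction.

The ideal $J=J(\Gamma_N)$ is generated by the complements of chains, which are the vertex covers of the incomparability graph. Taking complements in the claim gives $\operatorname{sdepth}J\le n-3$. By Lemma 3.1, $J$ has a linear resolution and $\operatorname{depth}J\ge n-2$. In particular, $\Gamma_N$ is Cohen–Macaulay.

Suppose $\Gamma_N$ were partitionable, with $h_i$ intervals having $|R|=i$. Then (2) would equal $\sum_ih_iz^i(1+z)^{4-i}$. Divisibility by $(1+z)^2$ forces $h_4=h_3=0$, contradicting the claim. $\square$

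We will need a weighted form of the obstruction. The weight of a family is the sum of the weights of its members.

**Lemma 3.2.** *Let $\Gamma=\Gamma_N$ with $N=10^4$. There are positive weights $w$ on its faces and a constant $\gamma\in(0,1/4]$ such that $w(\Gamma)=2^{-4\gamma}|\Gamma|$ and*
$$w(T)\ge2^{\operatorname{rank}T-2}\,|T|\quad\text{for every interval }T\subseteq\Gamma.$$

*Proof.* Give weight $1/2$ to special triangles, $3/2$ to their mixed edges, $1$ to the other mixed faces, and $64$ to faces that are not mixed. Then
$$w(\Gamma)-|\Gamma|=63(4+40N)-N^2/2<0.$$
Also $w(\Gamma)\ge|\Gamma|/2$. This defines $\gamma$ in the stated range.

If $T$ contains a face that is not mixed, then $w(T)\ge64$. This suffices because $\operatorname{rank}T\le4$.

Otherwise all faces in $T$ have size between $2$ and $4$, so $\operatorname{rank}T\le2$. For rank at most $1$, use $w\ge1/2$. An interval of rank $2$ contains at most one special triangle. If it contains one, its bottom is a mixed edge of that triangle. In either case $w(T)\ge4$. $\square$

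## 4. Substitution

Let $\Omega=\Omega_0\sqcup\Omega_1$ be a set. The *profile* of $\omega\in\Omega^m$ is $\{i:\omega_i\in\Omega_1\}$. For $\mathcal P\subseteq2^{[m]}$, let $\mathcal P[\Omega]$ be the set of points of $\Omega^m$ whose profile lies in $\mathcal P$.

### Effect on resolutions

Say that a squarefree monomial ideal $J$ in $m$ variables has *margin $\beta$* if $\operatorname{Tor}_i(J,K)_j=0$ for all $i$ and all $j>m-\beta$. Every squarefree monomial ideal has margin $0$. Margins add under products of ideals in disjoint variables, since one may tensor their resolutions. By Lemma 3.1, $J(\Gamma_N)$ has margin $2$.

Let $J\subset K[y_1,\dots,y_m]$ be a nonzero proper squarefree monomial ideal. Let $0\ne B\subseteq A$ be squarefree monomial ideals in $q$ variables, allowing $A=(1)$. Take copies $B_i\subseteq A_i$ in $m$ disjoint blocks of variables, and define
$$M_\sigma=\prod_{i\in\sigma}B_i\prod_{i\notin\sigma}A_i,\qquad J[A,B]=\sum_{\sigma\in\mathcal U(J)}M_\sigma.$$
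This is a nonzero proper squarefree monomial ideal. With $\Omega=\mathcal U(A)$ and $\Omega_1=\mathcal U(B)$, we have
$$\mathcal U(J[A,B])=\mathcal U(J)[\Omega].$$

**Lemma 4.1.** *Suppose $J$ has margin $\beta$.*

(a) *If $A$ has margin $\alpha\ge0$, then $J[A,B]$ has margin $\alpha\beta$.*

(b) *If $A=(1)$, then $\operatorname{depth}J[A,B]\ge q\beta+1$.*

*Proof.* Take the minimal multigraded free resolution of $J$. Replace each free summand of degree $\sigma$ by $M_\sigma$. Replace each matrix entry $c\,y^{\sigma\setminus\sigma'}$ by $c$ times the inclusion $M_\sigma\subseteq M_{\sigma'}$. Do the same for the augmentation, with $\sigma'=\emptyset$. We obtain a complex
$$0\to E_p\to\cdots\to E_0\to J[A,B]\to0.\tag{3}$$

We check exactness in the multidegree of a monomial $u=u_1\cdots u_m$, written by blocks. If some $u_i\notin A_i$, all terms vanish. Otherwise put $\pi=\{i:u_i\in B_i\}$. Then $u\in M_\sigma$ exactly when $\sigma\subseteq\pi$. So this strand of (3) is the degree-$\pi$ strand of the augmented resolution of $J$, which is exact.

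Every summand $M_\sigma$ of $E_i$ satisfies $i+1\le|\sigma|\le m-\beta$. Split (3) into short exact sequences.

In (a), each such $M_\sigma$ has margin $\alpha(m-|\sigma|)\ge\alpha\beta$. The long exact Tor sequences give the result.

In (b), $\operatorname{depth}B\ge1$, so
$$\operatorname{depth}M_\sigma\ge q(m-|\sigma|)+|\sigma|\ge q\beta+i+1.$$
The Depth Lemma gives $\operatorname{depth}J[A,B]\ge\min_i(\operatorname{depth}E_i-i)\ge q\beta+1$. $\square$

### Effect on partitions

For nonempty $\mathcal P\subseteq2^{[m]}$, let $\tau(\mathcal P)$ be the largest $r$ such that the indicator function $\mathbf 1_{\mathcal P}$ is a nonnegative real combination of indicators of intervals of rank at least $r$. Replacing every member of $\mathcal P$ by its complement does not change $\tau$. Write $\tau(J)=\tau(\mathcal U(J))$.

All measures below are nonnegative and finitely supported.

**Lemma 4.2 (transfer).** *For each nonempty $\mathcal P\subseteq2^{[m]}$ there is $\kappa\in(0,1)$ with the following property.*

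*Let $\mu_0,\mu_1,e$ be measures on any set $\Omega=\Omega_0\sqcup\Omega_1$. Assume that $\mu_j$ is supported on $\Omega_j$, and that*
$$1-\kappa\le\mu_j(\Omega)\le1\quad(j=0,1),\qquad e(\Omega)\le\kappa.$$
*Call $T\subseteq\Omega$ **balanced** if $|\mu_0(T)-\mu_1(T)|\le e(T)$, and **negligible** if $\mu_0(T),\mu_1(T)\le e(T)$.*

*Suppose $\mathbf 1_{\mathcal P[\Omega]}=\sum_Qc_Q\mathbf 1_Q$ is a finite sum over boxes $Q=T_1\times\dots\times T_m$, with all $c_Q>0$. Then some box has no negligible factor and at most $\tau(\mathcal P)$ balanced factors.*

*Proof.* Let $\mathcal C$ be the cone of functions on $2^{[m]}$ generated by the indicators of intervals of rank greater than $\tau(\mathcal P)$. It is finitely generated, hence closed, and it does not contain $\mathbf 1_{\mathcal P}$. Choose $\kappa$ so that the sup-norm distance from $\mathbf 1_{\mathcal P}$ to $\mathcal C$ exceeds $2m\kappa$.

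Suppose the conclusion fails. For a box $Q$ and $j\in\{0,1\}$, put
$$p_i(j)=\begin{cases}0&\text{if }T_i\text{ is negligible},\\ \min\{\mu_0(T_i),\mu_1(T_i)\}&\text{if }T_i\text{ is balanced but not negligible},\\ \mu_j(T_i)&\text{otherwise}.\end{cases}$$
Identify $\sigma\subseteq[m]$ with its $0/1$ vector, and let $\varphi_Q(\sigma)=\prod_ip_i(\sigma_i)$. Either $\varphi_Q=0$, or $\varphi_Q$ is nonnegative and independent of more than $\tau(\mathcal P)$ coordinates. In both cases $\varphi_Q\in\mathcal C$.

Let $\mu_\sigma=\mu_{\sigma_1}\otimes\dots\otimes\mu_{\sigma_m}$. Since $0\le\mu_j(T_i)-p_i(j)\le e(T_i)$, we have
$$0\le\mu_\sigma(Q)-\varphi_Q(\sigma)\le\sum_ie(T_i)\prod_{l\ne i}\mu_{\sigma_l}(T_l).$$
The right side is the mass of $Q$ under a measure that does not depend on $Q$ and has total mass at most $m\kappa$. Because $\sum c_Q\mathbf 1_Q\le1$, summing gives
$$0\le\mu_\sigma(\mathcal P[\Omega])-\sum_Qc_Q\varphi_Q(\sigma)\le m\kappa.$$
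The measure $\mu_\sigma$ is supported on points of profile $\sigma$. Hence $\mu_\sigma(\mathcal P[\Omega])$ is within $m\kappa$ of $\mathbf 1_{\mathcal P}(\sigma)$. So the element $\sum c_Q\varphi_Q$ of $\mathcal C$ is within $2m\kappa$ of $\mathbf 1_{\mathcal P}$, a contradiction. $\square$

The next estimates will show that large intervals are balanced.

**Lemma 4.3.** *Let $0<\eta<1/2$, and choose an integer $\ell\ge1$ with $(1-\eta)^\ell\le\eta$.*

(a) *Let $g_0,\dots,g_{\ell+1}\ge0$ and $\lambda\in[0,1]$. If $|g_i-\lambda g_{i+1}|\le\eta g_{i+1}$ for $0\le i\le\ell$, then*
$$|g_0-g_1|\le3\eta(g_1+g_{\ell+1}).$$

(b) *There is $s_0$ such that, for all $s\ge s_0$ and all integers $\rho,t$, the function $g(j)=\binom{s}{j-\rho}$ satisfies*
$$|g(t)-g(t-1)|\le3\eta\big(g(t-1-\ell)+g(t-1)+g(t)+g(t+\ell)\big).\tag{4}$$

*Proof.* (a) If $\lambda\ge1-2\eta$, then $|g_0-g_1|\le3\eta g_1$. Otherwise $g_i\le(1-\eta)g_{i+1}$ for all $i$, and so $0\le g_1-g_0\le g_1\le\eta g_{\ell+1}$.

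(b) We may assume $\rho=0$. The inequality is symmetric under $t\mapsto s+1-t$ and is trivial for $t<0$, so assume $0\le t\le(s+1)/2$. For $t\le j\le t+\ell$,
$$\frac{g(j-1)}{g(j)}=\frac j{s+1-j}=\frac t{s+1-t}+O(\ell/s).$$
For large $s$, apply (a) to $g(t-1),\dots,g(t+\ell)$. $\square$

## 5. Amplification and the proof of Theorem B

**Proposition 5.1.** *For every $\varepsilon>0$ there is a nonzero proper squarefree monomial ideal $J$ with a margin $\beta\ge1$ such that $\tau(J)<\varepsilon\beta$.*

*Proof.* Let $\theta$ be the infimum of $\tau(J)/\beta$ over all nonzero proper squarefree monomial ideals $J$ and their integer margins $\beta\ge1$. Such pairs exist, so $\theta$ is finite. Take $\Gamma,w,\gamma$ from Lemma 3.2. We show that $\theta\le(1-\gamma)\theta$, which forces $\theta=0$.

Fix a pair $(J,\beta)$ in $m$ variables. Take $\kappa$ from Lemma 4.2 for $\mathcal U(J)$. Put $\eta=\kappa/13$, and take $\ell,s_0$ from Lemma 4.3. Let $k\ge s_0$ be large.

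*The substitution.* Let $A$ be the product of $k$ copies of $J(\Gamma)$ in disjoint variables. It has margin $2k$. Complementation identifies $\Omega=\mathcal U(A)$ with $\Gamma^k$ and preserves ranks of intervals. Let $w_k$ be the product weight on $\Omega$.

Let $n_j$ be the number of members of $\Omega$ of size $j$, and choose $t$ maximizing $n_t$. Only $4k+1$ sizes occur, so
$$n_t\ge|\Gamma|^k/(4k+1).$$
Let $\Omega_1$ consist of the members of size at least $t$, and let $B\subseteq A$ be the corresponding ideal. By Lemma 4.1(a), $J'=J[A,B]$ has margin $2k\beta$.

*The measures.* Let $\nu_j$ give mass $1/n_t$ to each member of $\Omega$ of size $j$. Put
$$\mu_0=\nu_{t-1},\qquad\mu_1=\nu_t,\qquad e=3\eta(\nu_{t-1-\ell}+\nu_{t-1}+\nu_t+\nu_{t+\ell})+\frac{2^{2\gamma k}}{n_t}\,w_k.$$
Then $\mu_1(\Omega)=1$, and for large $k$,
$$e(\Omega)\le12\eta+(4k+1)2^{-2\gamma k}\le\kappa.$$
By (2), $\sum n_jz^j$ is a nonnegative combination of polynomials $z^\rho(1+z)^{2k}$. Summing (4) over this combination gives $0\le n_t-n_{t-1}\le12\eta n_t$. Hence $1-\kappa\le\mu_0(\Omega)\le1$.

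*Intervals in $\Omega$.* An interval $[R,F]$ of rank $s$ has $\binom{s}{j-|R|}$ members of size $j$. By (4), it is balanced if $s\ge s_0$.

Every interval $T\subseteq\Omega$ corresponds to a product of $k$ intervals of $\Gamma$. Lemma 3.2 therefore gives
$$w_k(T)\ge2^{\operatorname{rank}T-2k}|T|.$$
If $\operatorname{rank}T\ge2(1-\gamma)k$, it follows that $e(T)\ge|T|/n_t$, so $T$ is negligible.

*Conclusion.* An interval in $\mathcal U(J')=\mathcal U(J)[\Omega]$ is a box of $m$ intervals in $\Omega$. Consider any expression of $\mathbf 1_{\mathcal U(J')}$ as a positive combination of indicators of intervals. By Lemma 4.2, some box in it has all factors of rank less than $2(1-\gamma)k$, and at most $\tau(J)$ factors of rank at least $s_0$. Thus
$$\tau(J')\le2(1-\gamma)k\,\tau(J)+ms_0.$$
Divide by $2k\beta$ and let $k\to\infty$, noting that $m$ and $s_0$ do not depend on $k$. We get $\theta\le(1-\gamma)\tau(J)/\beta$. Now take the infimum over $(J,\beta)$. $\square$

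A second substitution turns a bound on ranks into a bound on the sizes of tops.

**Proposition 5.2.** *Let $\mathcal P\subseteq2^{[m]}$ be nonempty and let $0<\delta<1$. For sufficiently large $t$, put $q=t^2$, $\Omega=2^{[q]}$ and $\Omega_1=\{Z:|Z|\ge t\}$. Then every interval partition of $\mathcal P[\Omega]$ has a top of size at most $(\tau(\mathcal P)+m\delta)q$.*

*Proof.* Take $\kappa$ from Lemma 4.2, put $\eta=\kappa/12$, and take $\ell$ from Lemma 4.3. Let $\nu_j$ be the uniform probability measure on the $j$-subsets of $[q]$. Put
$$\mu_0=\nu_{t-1},\qquad\mu_1=\nu_t,\qquad e=3\eta(\nu_{t-1-\ell}+\nu_{t-1}+\nu_t+\nu_{t+\ell}).$$
By Lemma 4.2, it suffices to show that every interval $[R,F]\subseteq\Omega$ with $|F|\ge\delta q$ is balanced. That is, we must prove (4) for
$$g(j)=\nu_j([R,F])=\binom{f-\rho}{j-\rho}\Big/\binom qj,\qquad \rho=|R|,\quad f=|F|.$$

If $\rho>t$, the left side of (4) is zero. So assume $\rho\le t$. For $j\ge\rho$ with $|j-t|\le\ell$,
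$$\frac{g(j-1)}{g(j)}=\Big(1-\frac\rho j\Big)\frac{q-j+1}{f-j+1}=\lambda+O(1/t),\qquad\text{where }\lambda=\Big(1-\frac\rho t\Big)\frac qf.$$
The implied constant depends only on $\delta$ and $\ell$.

If $\lambda\le1$, apply Lemma 4.3(a) to $g(t-1),g(t),\dots,g(t+\ell)$.

If $\lambda>1$, then $t-\rho>\delta t>\ell$. So $g(j)/g(j-1)=1/\lambda+O(1/t)$ for $t-\ell\le j\le t$. Apply Lemma 4.3(a), with parameter $1/\lambda$, to $g(t),g(t-1),\dots,g(t-1-\ell)$. $\square$

**Proof of Theorem B.** By Proposition 5.1, choose $J$ in $m$ variables with integer margin $\beta\ge1$ and $\tau(J)<\varepsilon\beta/2$. Choose $\delta\in(0,1)$ with $m\delta<\varepsilon\beta/2$. Let $t$ be large, put $q=t^2$, and let $B$ be generated by all squarefree monomials of degree $t$ in $q$ variables.

*Ideals.* For $I=J[(1),B]$, Lemma 4.1(b) and Proposition 5.2 give
$$\operatorname{depth}I>q\beta,\qquad\operatorname{sdepth}I\le(\tau(J)+m\delta)q<\varepsilon q\beta.$$

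*Quotients.* Write $J=J(\Delta)$, so that $\tau(\Delta)=\tau(J)$. We first check that $I_\Delta$ also has margin $\beta$.

By Hochster's first formula, $\operatorname{lk}_\Delta E$ is acyclic whenever $|E|<\beta$; here the void complex counts as acyclic. If a complex and the link of a vertex are both acyclic, then so is the deletion of that vertex, by the long exact homology sequence. Induction on $|D|$ now shows that deleting the vertices in $D$ from $\operatorname{lk}_\Delta E$ leaves an acyclic complex, whenever $D,E$ are disjoint and $|D|+|E|<\beta$. Taking $E=\emptyset$ and applying Hochster's second formula shows that $I_\Delta$ has margin $\beta$.

The ideal $I'=I_\Delta[(1),B]$ is the Stanley–Reisner ideal of $\Delta[\Omega]$. Lemma 4.1(b) and Proposition 5.2 give
$$\operatorname{depth}S/I'\ge q\beta,\qquad\operatorname{sdepth}S/I'<\varepsilon q\beta.$$

Finally, pass to the faces of size at most $q\beta$. Their Stanley–Reisner ring is Cohen–Macaulay of depth $q\beta$. Its Stanley depth is at most that of $S/I'$, because an interval partition of this skeleton extends to $\Delta[\Omega]$ by adding the larger faces as singletons. $\square$

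## 6. Herzog's conjecture

**Proof of Theorem C.** Let $\Delta\subseteq2^{[6]}$ have facets $12,13,14,23,24,5,6$.

The only intervals of positive rank in $\Delta$ that contain the vertex $5$ or the vertex $6$ are $[\emptyset,5]$ and $[\emptyset,6]$. A combination of intervals of positive rank equal to $\mathbf 1_\Delta$ would give both coefficient $1$, and so would cover $\emptyset$ twice. Hence $\tau(\Delta)=0$.

In contrast, the nonfaces can be partitioned into intervals of rank $1$. First pair each nonface $Z$ not containing $1$ with $Z\cup\{1\}$. This leaves only $15,16,123,124$. Then replace the pairs
$$(25,125),\quad(235,1235),\quad(26,126),\quad(246,1246)$$
by
$$(15,125),\quad(25,235),\quad(123,1235),\quad(16,126),\quad(26,246),\quad(124,1246).$$

Let $\mathcal P=\mathcal U(J(\Delta))$. Then $\mathcal P$ is closed upward, $\tau(\mathcal P)=0$, and $2^{[6]}\setminus\mathcal P$ is partitioned into intervals of rank $1$. Consequently, for any $\Omega=\Omega_0\sqcup\Omega_1$:

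> $(*)$ The set $\Omega^6\setminus\mathcal P[\Omega]$ is a finite disjoint union of boxes in which one factor is $\Omega$ and each other factor is $\Omega_0$ or $\Omega_1$.

*The squarefree statement.* Take $\Omega$ as in Proposition 5.2, and define $I$ by $\mathcal U(I)=\mathcal P[\Omega]$. Then $\operatorname{sdepth}I\le6\delta q$. Splitting the factors $\Omega_0,\Omega_1$ in $(*)$ into singletons gives $\operatorname{sdepth}S/I\ge q$. It remains to choose $\delta<\varepsilon/6$.

*The statement with $\operatorname{sdepth}I\le6$.* Fix $q$. Let $\Omega$ be the set of all monomials in $q$ variables, and let $\Omega_1$ consist of those of degree at least $t$. Then $\mathcal P[\Omega]$ spans a monomial ideal $I$ in $6q$ variables. The spans of $\Omega_0$ and $\Omega_1$ have Stanley decompositions, so $(*)$ gives $\operatorname{sdepth}S/I\ge q$.

Let $\nu_j$ give mass $\binom{t+q-1}{q-1}^{-1}$ to each monomial of degree $j$. Put
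$$\mu_0=\nu_{t-1},\qquad\mu_1=\nu_t,\qquad e=\nu_{2t}/t.$$
Then $\mu_0(\Omega)\le\mu_1(\Omega)=1$. As $t\to\infty$, we have $\mu_0(\Omega)\to1$ and $e(\Omega)\to0$. So Lemma 4.2 applies for large $t$.

Let $h$ be the Hilbert function of a space $uK[Z]$ in one block, with $|Z|\ge2$. Its first differences are nonnegative and nondecreasing. Therefore
$$0\le h(t)-h(t-1)\le h(2t)/t,$$
and the monomials of $uK[Z]$ form a balanced set.

A Stanley decomposition of $I$ partitions $\mathcal P[\Omega]$ into boxes. By Lemma 4.2, one of them has no balanced factor. The corresponding Stanley space has at most one free variable in each of the six blocks. Hence $\operatorname{sdepth}I\le6$. $\square$

## 7. Powers

**Proof of Corollary D.** For a nonzero proper monomial ideal $I\subset S$, put
$$S'=S[x,y],\qquad L=(x^2,y^2)+xyIS'.$$
Since $(xy)^2\in(x^2,y^2)^2$, we have
$$L^k=(x^2,y^2)^k+xy(x^2,y^2)^{k-1}I.$$

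Decompose by the exponents of $x$ and $y$. As an $S$-module, $S'/L^k$ is a finite direct sum of copies of $S$ and $k$ copies of $S/I$. The latter correspond to the monomials $x^ay^b$ with $a,b$ odd and $a+b=2k$. The variables $x,y$ act nilpotently, so depth may be computed over $S$. Hence
$$\operatorname{depth}S'/L^k=\operatorname{depth}S/I,\qquad\operatorname{depth}L^k=\operatorname{depth}I.$$

For a monomial $u\in S$, we have $x^{2k-1}yu\in L^k$ exactly when $u\in I$. Restrict a Stanley decomposition of $L^k$, or of $S'/L^k$, to the monomials of the form $x^{2k-1}yu$. This gives a Stanley decomposition of $I$, or of $S/I$, and each surviving space loses at most two variables. Thus
$$\operatorname{sdepth}L^k\le\operatorname{sdepth}I+2,\qquad\operatorname{sdepth}S'/L^k\le\operatorname{sdepth}S/I+2.$$
By Theorem B, we may choose $I$ so that depth exceeds Stanley depth by at least $3$ for $I$, or respectively for $S/I$. $\square$

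## 8. Remaining questions

Theorem B rules out every linear lower bound for Stanley depth in terms of depth. It does not decide whether Stanley depth can stay bounded while depth tends to infinity. Also, $P_N$ is not the face poset of a simplicial complex, so Theorem A does not decide whether barycentric subdivisions of Cohen–Macaulay complexes are partitionable.
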